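\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\title[Dolbeault Langlands at all levels]{Dolbeault geometric Langlands at all levels for $\mathrm{GL}_r$ with reduced spectral curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
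\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bgm}{B\mathbb{G}_m}
\newcommand{\LL}{\operatorname{L}}
\newcommand{\IndL}{\operatorname{IndL}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\QCoh}{\operatorname{QCoh}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\APerf}{\operatorname{APerf}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\begin{abstract}
Donagi and Pantev predicted a Fourier--Mukai duality for the stack of all Higgs bundles. Beyond the elliptic locus this stack is not quasi-compact, and the precise conjecture of P\u{a}durariu and Toda is asymmetric: it has semistable Higgs bundles on one side and a limit category on the other.

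We prove a duality with no stability condition on either side, for $\GL_r$ in every rank and for all reduced spectral curves. Arinkin's transform, integrated over the whole stack, converges on coherent complexes which are positive at infinity, and it is an equivalence onto those which are negative at infinity. We define limit categories at every real level $\kappa$, and show that this equivalence exchanges the levels $\kappa$ and $-1/\kappa$. This is a Dolbeault form of the quantum geometric Langlands correspondence, valid at rational and irrational levels. The equivalence conjectured by P\u{a}durariu and Toda appears as the boundary case $\kappa=\infty$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}
Let $C$ be a smooth projective curve of genus $g$, and let $L$ be a line bundle on $C$ of degree $\ell>0$. The main example is $L=\Omega_C$ with $g\geq 2$. Fix $r\geq 1$, and let $\rB^{\mathrm{red}}\subset\bigoplus_{i=1}^rH^0(L^i)$ be the locus of reduced spectral curves. Let $\cB$ be a smooth connected quasi-projective scheme with a morphism to $\rB^{\mathrm{red}}$, for instance $\rB^{\mathrm{red}}$ itself, and let $\cC\to\cB$ be the family of spectral curves. We write
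\[
\cH=\coprod_{d\in\ZZ}\cH(d)\to\cB
\]
for the stack of \emph{all} $L$-twisted Higgs bundles over $\cB$. Its points are the rank one torsion-free sheaves on the curves $\cC_b$, and $d$ is their degree.

Let $\cP$ be the Arinkin sheaf on $\cH\times_{\cB}\cH$. The conjecture of Donagi--Pantev~\cite{DP} asks for
\begin{align}\label{intro:Phi}
\Phi(A)=p_{2*}(p_1^*A\otimes\cP)
\end{align}
to be an equivalence. If some $\cC_b$ is reducible, then $\cH(d)$ has infinitely many Harder--Narasimhan strata. The direct image in \eqref{intro:Phi} is then an infinite limit, and it is not clear where $\Phi$ is defined or invertible.

P\u{a}durariu and Toda~\cite{PTlim} replace the source by the semistable locus and the target by a limit category. They remark that their conjecture should relate two ``slope categories'' in a modified duality between the full stacks. The purpose of this paper is to construct a duality between the full stacks, together with categories of all slopes.

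A \emph{splitting} is a point of $\cH$ with a decomposition $\nu=(F_1,F_2)$ into two non-zero summands. Let $X_\nu$ be the support of $F_1$, let $n_\nu$ be its degree, normalized as in \eqref{def:deg}, and let $N_\nu$ be the intersection number of the supports of $F_1$ and $F_2$. Scaling $F_1$ gives a map $\nu\colon\bgm\to\cH$. We write $\wt_\nu(A)$ for the set of weights of the cohomology of $\nu^*A$, and set
\[
\mu_A(n):=\sup\{m: m\in\wt_\nu(A),\ n_\nu=n\}.
\]

\begin{defn}\label{def:pm}
Let $A\in\Coh(\cH(d))_w$ have central weight $w$, and suppose that $\mu_A(n)<\infty$ for all $n$. We call $A$ \emph{positive} if $\mu_A(n)\to-\infty$ as $n\to+\infty$, and \emph{negative} if $\mu_A(n)\to-\infty$ as $n\to-\infty$. These objects form full subcategories $\Coh^{+}(\cH(d))_w$ and $\Coh^{-}(\cH(d))_w$.
\end{defn}

No rate of growth is imposed. For example, let $\Theta$ be the inverse of the determinant of cohomology. The tensor product of $\Theta^h$ with a tautological bundle is positive for $h>0$ and negative for $h<0$. The derived dual $\DD$ exchanges $\Coh^+$ and $\Coh^-$.

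\begin{thm}\label{thm:main}
For all $d,e\in\ZZ$, the transform \eqref{intro:Phi} is a $\cB$-linear equivalence
\[
\Phi\colon\Coh^{+}(\cH(d))_{-e}\stackrel{\sim}{\to}\Coh^{-}(\cH(e))_{d}.
\]
Its inverse is $\DD\Phi\DD$. Both functors preserve perfect complexes.
\end{thm}

Now let $\kappa\in\RR$ and $\eta\in\Pic(\cC)_{\RR}$. Write $\deg\eta$ for the degree of $\eta$ on the fibers, and $\eta_\nu$ for its degree on $X_\nu$.

\begin{defn}\label{def:L}
Suppose that $w:=\deg\eta-\kappa d$ is an integer. The \emph{limit category of level $\kappa$} is the full subcategory $\LL(\cH(d))_{\kappa,\eta}\subset\Coh(\cH(d))_w$ of objects $A$ such that
\begin{align}\label{window}
\wt_\nu(A)\subset\eta_\nu-\kappa n_\nu+\left[-\tfrac12N_\nu,\tfrac12N_\nu\right]
\end{align}
for every splitting $\nu$, and the upper endpoint is not attained for $n_\nu\ll0$.
\end{defn}

For $\kappa=0$, the condition \eqref{window} is the weight condition of~\cite{PTlim}; see Subsection~\ref{subsec:limit}. In general it is that condition twisted by a real power of $\Theta$. The role of level $\infty$ is played by the stack $\cH^{\eta\text{-ss}}\subset\cH(\deg\eta)$ of $\eta$-semistable sheaves.

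\begin{thm}\label{thm:level}
\emph{(1)} Let $\kappa>0$ be real, and suppose that $e:=\kappa d-\deg\eta$ is an integer. Then the equivalence of Theorem~\ref{thm:main} restricts to an equivalence
\[
\LL(\cH(d))_{\kappa,\eta}\stackrel{\sim}{\to}\LL(\cH(e))_{-1/\kappa,\,\eta/\kappa}.
\]
\emph{(2)} Let $\deg\eta=d$ and $e\in\ZZ$. Integration over the semistable locus gives equivalences
\[
\Coh(\cH^{\eta\text{-}\mathrm{ss}})_{-e}\stackrel{\sim}{\to}\LL(\cH(e))_{0,\eta},\qquad
\QCoh(\cH^{\eta\text{-}\mathrm{ss}})_{-e}\stackrel{\sim}{\to}\IndL_{\mathcal N}(\cH(e))_{\eta}.
\]
\end{thm}

Part (2) is the boundary case $\kappa=\infty$ of (1). For $L=\Omega_C$ and the usual stability, it is the conjecture of~\cite{PTlim} over $\rB^{\mathrm{red}}$. Since tensoring by $\Theta$ raises the level by one, levels in the same $\mathrm{SL}_2(\ZZ)$-orbit are related by equivalences.

\begin{cor}\label{cor:main}
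\emph{(1)} Every limit category of rational level is $\cB$-linearly equivalent to $\Coh(\cH^{\eta\text{-}\mathrm{ss}})_w$ for some $\eta$ and $w$.

\emph{(2)} Let $\Coh^{\mathrm{bd}}$ denote the complexes whose weights are bounded independently of $\nu$. Then $A\mapsto\Theta\otimes\Phi(\Theta\otimes A)$ is an autoequivalence of $\bigoplus_{d,w}\Coh^{\mathrm{bd}}(\cH(d))_w$.
\end{cor}

\begin{remark}
Take $L=\Omega_C(D)$ for an effective divisor $D$. Fix the restriction of the characteristic polynomial to $D$, and suppose that it has distinct roots at one point of $D$. Then every spectral curve is reduced. So for these meromorphic Hitchin systems, tame or wild, our results hold over the whole Hitchin base. The residues and the parameter $\eta$ need not be generic.
\end{remark}

\subsection{Summary of the ingredients}\mbox{}

\noindent{\bf (i) The polyhedron of a sheaf.}
The stability parameters for which a sheaf $E$ is semistable form a polyhedron $\Pi(E)$. Convex sets of parameters give open substacks of $\cH$, and cutting a convex set gives a Mayer--Vietoris triangle.

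\smallskip
\noindent{\bf (ii) Weights of the Arinkin sheaf.}
The Cohen--Macaulay property alone bounds the weights of $\cP_E$ in terms of $\Pi(E)$. No resolution of $\cP_E$ is needed, so there is no restriction on the singularities.

\smallskip
\noindent{\bf (iii) Rotation of degrees and weights.}
Up to an error $N_\nu/2$, the functor $\Phi$ acts on pairs (degree, weight) by the rotation $(n,m)\mapsto(-m,n)$. This is the source of $\kappa\mapsto-1/\kappa$.

\smallskip
\noindent{\bf (iv) Orthogonality of the unstable strata.}
The total contribution to $\Phi(A)$ of the infinitely many unstable strata is left orthogonal to the limit category of level zero. This is the main step toward inverting $\Phi$.

\subsection{History}
For smooth spectral curves, Theorem~\ref{thm:main} is Mukai's theorem~\cite{Mu}; see also~\cite{DP}. For integral curves there are no splittings, and it is Arinkin's theorem~\cite{Ar}. Melo--Rapagnetta--Viviani~\cite{MRV} proved the duality for fine compactified Jacobians of reduced curves. We use their theorem, and the extension of Arinkin's sheaf in~\cite{Li}.

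Limit categories were introduced in~\cite{PTlim}, building on the windows of~\cite{SVdB,HLS}. Toda proved the conjecture of~\cite{PTlim} for $\GL_2$ over $\rB^{\mathrm{red}}$ in~\cite{T1}. In~\cite{T2} he proved it for $\GL_r$ and $\mathrm{SL}_r/\mathrm{PGL}_r$ when the spectral curves have type $A$ singularities. He extended the conjecture to surfaces in~\cite{T3}, where a proof for twisted $\GL_2$-Higgs bundles over the whole base is announced. In all of these equivalences one side is quasi-compact.

Two ideas come from Toda's papers. The bound in Proposition~\ref{prop:P}(2) was found there for type $A$ singularities, by means of explicit resolutions. The method of perturbing the stability, showing that a local cohomology group vanishes, and then applying~\cite{MRV} is in~\cite[Section~5]{T1}. Our vanishing criterion is a form of Teleman's quantization theorem~\cite{Te,HL1}. Its use for positive line bundles on non-quasi-compact stacks goes back to~\cite{TW,HL3}.

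The quantum geometric Langlands conjecture~\cite{St,KW,Ga} relates twisted D-modules on stacks of bundles at levels $\kappa$ and $-1/\kappa$. See~\cite{PR} for the abelian case, \cite{Tr} for a generic version in positive characteristic, and the preprint~\cite{OA} for irrational levels. Theorem~\ref{thm:level} is an analogue for coherent sheaves. We do not use these works, and we do not construct a degeneration from twisted D-modules.

\subsection{Outline of the proof of Theorem~\ref{thm:main}}
\begin{step}
For positive $A$, only finitely many Harder--Narasimhan strata contribute to $\Phi(A)$ on a given quasi-compact open set. The weight estimates then show that $\Phi(A)$ is negative (Section~\ref{sec:transform}).
\end{step}
\begin{step}
Let $\Phi^\alpha$ be integration over the $\alpha$-semistable locus. We show that $\Phi(A)$ and $\Phi^\alpha(A)$ have the same maps to the image of $\Phi^\alpha$ (Proposition~\ref{prop:orth}). Applying this to positive line bundles, we deduce from~\cite{MRV} that $\Phi^\alpha$ is fully faithful on perfect complexes (Proposition~\ref{prop:ff}).
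\end{step}
\begin{step}
We glue over all $\alpha$ by Mayer--Vietoris, and find that $\Phi$ is fully faithful on positive perfect complexes. Its left adjoint is $\DD\Phi\DD$, which is then fully faithful as well. A formal argument extends the equivalence to coherent complexes.
\end{step}

\subsection{Toward non-reduced spectral curves}
We prove nothing for non-reduced curves or for other groups, although we expect both theorems to have analogues there. Reducedness is used for the existence of $\cP$ and for the density of line bundles in the fibers. It also ensures that automorphism groups are tori, so that every stability condition has a perturbation without strictly semistable objects.

\subsection{Notation and conventions}
The ground field $k$ is algebraically closed of characteristic zero, and points are $k$-points. All functors are derived, and $\Hom$ denotes the complex of morphisms. We write $\Coh$ (resp.\ $\APerf$) for complexes with coherent cohomology which are bounded (resp.\ bounded above) on each quasi-compact open substack. We set $\DD=\mathcal{H}om(-,\cO)$. For a locally closed subset $Y$, we write $\Gamma_Y(A)$ for cohomology with supports in $Y$.

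All the quasi-compact stacks of sheaves below are quotients of quasi-projective schemes by linear groups. On them $\Gamma_Y$ commutes with colimits and has finite cohomological dimension. Moreover $\QCoh$ is compactly generated, and its compact objects are the perfect complexes~\cite{BFN,DG}.

\section{Preliminary}
In this section we fix notation for weights, describe an \'etale local setting, and recall the Arinkin sheaf.

\subsection{Degrees and weights}
Put $\rho=g-1+(r-1)\ell/2$. Let $X\subset\cC_b$ be a subcurve of degree $r_X$ over $C$. For a rank one torsion-free sheaf $F$ on $X$, we set
\begin{align}\label{def:deg}
d(F):=\chi(F)+r_X\rho\in\tfrac12\ZZ.
\end{align}
This is additive in exact sequences. For $X=\cC_b$ it equals $\chi(F)-\chi(\cO_{\cC_b})$. A sheaf $E\in\cH(\deg\eta)$ is \emph{$\eta$-semistable} if $d(E')\leq\deg(\eta|_{\Supp E'})$ for every subsheaf $E'\subset E$.

For a splitting $\nu=(F_1,F_2)$ with $X=X_\nu$, we have $n_\nu=d(F_1)$ and $N_\nu=\ell r_X(r-r_X)\geq1$. The formula for the genus of a spectral curve gives
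\begin{align}\label{eq:OX}
d(\cO_X)=N_\nu/2.
\end{align}
The line bundle $\Theta$ has weight $r_X\rho-n_\nu$ at $\nu$. If $A$ has central weight $w$ and $\nu^{\mathrm{op}}=(F_2,F_1)$, then
\begin{align}\label{eq:op}
\wt_{\nu^{\mathrm{op}}}(A)=w-\wt_\nu(A).
\end{align}
So upper bounds on weights at all splittings imply lower bounds. Also $\wt_\nu(A\otimes A')=\wt_\nu(A)+\wt_\nu(A')$.

\subsection{The local setting}
We write $[r]=\{1,\dots,r\}$. For $x\in\RR^r$ and $I\subset[r]$ we set $x(I)=\sum_{i\in I}x_i$. Let $\RR^r_d$ be the affine space $x([r])=d$.

\begin{assum}\label{assum}
The scheme $\cB$ is smooth and affine, and the following hold.
\begin{enumerate}
\item[(a)] The preimage in $\cC$ of some point of $C$ is a disjoint union of sections $s_1,\dots,s_r$. Thus a subcurve $X\subset\cC_b$ is determined by its \emph{type} $I=\{i:s_i(b)\in X\}$, and $r_X=|I|$.
\item[(b)] If a class $\eta$ is given, there is a vector in $\RR^r$, also written $\eta$, such that $\deg(\eta|_X)=\eta(I)$ for every subcurve $X$ of type $I$.
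\item[(c)] The scheme $\cB$ is closed in a smooth affine scheme $\cB'$, and $(\cC,s_i)$ extends to a family $\cC'\to\cB'$ of connected reduced projective curves with planar singularities. The divisor $\sum s_i$ is relatively ample and lies in the smooth locus. The map from $\cB'$ to the stack of curves is smooth.
\end{enumerate}
\end{assum}

Let $\cH'\to\cB'$ be the stack of rank one torsion-free sheaves on the fibers of $\cC'$. The next lemma is proved in Subsection~\ref{subsec:local}.

\begin{lemma}\label{lem:local}
Assumption~\ref{assum} holds \'etale locally on $\cB$, and it is preserved by affine \'etale base change. The stack $\cH'$ is smooth, and it is flat over $\cB'$. Line bundles are dense in each of its fibers.
\end{lemma}

In particular $\cH$ is a local complete intersection, so $\DD$ is an anti-equivalence of $\Coh(\cH)$. Under Assumption~\ref{assum} we write $I_\nu$ for the type of $X_\nu$, and $N_I=\ell|I|(r-|I|)$.

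\begin{lemma}\label{lem:wt}
Under Assumption~\ref{assum}, the following hold.
\begin{enumerate}
\item Push-forward along $\cH_b\hookrightarrow\cH$ or $\cH\hookrightarrow\cH'$ does not change $\wt_\nu$ on $\APerf$.
\item For $A\in\Coh$, the set $\wt_\nu(A)$ is finite and $\wt_\nu(\DD A)=-\wt_\nu(A)$.
\item Let $U,V\subset\cH$ be open, and let $\mathcal A\subset\Coh(U)$ be a thick subcategory. An exact functor $T\colon\mathcal A\to\Coh(V)$ which vanishes on $\mathcal A\cap\Perf(U)$ is zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Each immersion $i$ in (1) is a flat base change of a closed immersion of smooth affine schemes. So $i^*i_*A$ has a finite filtration with graded pieces $A\otimes\wedge^jM[j]$, $j\geq0$, where $M$ is a vector bundle from the base. The piece $j=0$ is a quotient. As $M$ has weight zero, no new weights appear in $\nu^*i^*i_*A$. In each weight the top cohomology of $\nu^*A$ survives. This proves (1).

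Now let $i\colon\cH\hookrightarrow\cH'$. For coherent $A$ the complex $i_*A$ is perfect, and (2) follows from (1) and Grothendieck duality. For (3), note that $A\otimes\wedge^jM$ is a summand of a finite sum of copies of $A$. Hence $i^*i_*A\in\mathcal A\cap\Perf(U)$. So $T(A)$ is a finite iterated extension of summands of sums of the objects $T(A)[j+1]$ with $j\geq1$. Then $T(A)$ has no top cohomology sheaf on any quasi-compact open set, and it vanishes.
\end{proof}

By (2) and \eqref{eq:op}, we have $\mu_{\DD A}(n)=\mu_A(d-n)-w$ for $A\in\Coh(\cH(d))_w$. So $\DD$ exchanges $\Coh^+$ and $\Coh^-$.

\subsection{Limit categories}\label{subsec:limit}
Let $\deg\eta=d$. We define $\IndL_{\mathcal N}(\cH(e))_\eta\subset\QCoh(\cH(e))_d$ as follows. An object belongs to it if its restriction to each quasi-compact open $V$ lies in the subcategory generated under colimits by the perfect complexes on $V$ which satisfy \eqref{window} with $\kappa=0$.

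Suppose that $L=\Omega_C$ and that $\eta$ is pulled back from $C$. Then this is the limit category with nilpotent singular support of~\cite{PTlim}. Indeed, over $\rB^{\mathrm{red}}$ a coherent complex has nilpotent singular support exactly when it is perfect~\cite[Lemma~4.1]{T1}. Modulo the center, any cocharacter of $\operatorname{Aut}(F)$ is a non-negative combination of the cocharacters of a chain of splittings. The total positive weight of the cotangent complex is the same combination of the numbers $N_\nu$. So the condition of~\cite[Remark~2.7]{T1} for all maps $\bgm\to\cH$ is equivalent to \eqref{window} for all splittings.

\subsection{The Arinkin sheaf}
We use the following two theorems.

\begin{thm}\label{thm:P}
\emph{(\cite{Ar}, \cite[Section~3]{Li}; see \cite[Theorem~2.19, Remarks~2.20 and~2.23]{T1})}
There is a symmetric coherent sheaf $\cP$ on $\cH\times_{\cB}\cH$, flat over both factors. For $F\in\cH_b$, its restriction $\cP_F$ to $\cH_b\times\{F\}$ is maximal Cohen--Macaulay. Where $E$ or $F$ is a line bundle, $\cP$ is the line bundle with fiber
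\begin{align}\label{eq:P}
\det\Gamma(E\otimes F)\otimes\det\Gamma(E)^{-1}\otimes\det\Gamma(F)^{-1}\otimes\det\Gamma(\cO_{\cC_b}).
\end{align}
\end{thm}

On $\cH(d)\times_{\cB}\cH(e)$ the sheaf $\cP$ has central weights $(e,d)$. We regard $\cP_F$ as a sheaf on $\cH$ by push-forward.

\begin{thm}\label{thm:MRV}
\emph{(\cite[Theorem~A and the comments after it]{MRV})}
Let $U\subset\cH_b(d)$ and $V\subset\cH_b(e)$ be the semistable loci for two general polarizations of $\cC_b$, so that both are $\mathbb G_m$-gerbes over fine compactified Jacobians. The kernel $\cP$ defines an equivalence $\Coh(U)_{-e}\to\Coh(V)_d$.
\end{thm}

For a quasi-compact open $U\subset\cH(d)$, let $\Phi^U\colon\QCoh(U)_{-e}\to\QCoh(\cH(e))_d$ be the transform with kernel $\cP$. For quasi-compact opens $U\subset U'$ and $Y=U'\setminus U$, let $\Phi^Y(A)$ be the fiber of $\Phi^{U'}(A)\to\Phi^U(A)$. By base change,
\begin{align}\label{eq:fiber}
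\Phi^Y(A)|_F\cong\Gamma_Y(A\otimes\cP_F).
\end{align}
The precise meaning of \eqref{intro:Phi} is
\[
\Phi(A)=\Phi^{\cH(d)}(A):=\lim_U\Phi^U(A|_U),
\]
where the homotopy limit is taken in complexes of $\cO$-modules. It commutes with \'etale base change on $\cB$.

\begin{lemma}\label{lem:adj}
Let each of $U\subset\cH(d)$ and $V\subset\cH(e)$ be a quasi-compact open substack or the whole stack. For $A\in\Coh(U)_{-e}$ and $B\in\Coh(V)_d$ there is a natural isomorphism
\[
\Hom_V(B,\Phi^UA)\cong\Hom_U(\DD A,\Phi^V\DD B).
\]
\end{lemma}
\begin{proof}
By passing to limits, we may assume that $U$ and $V$ are quasi-compact. Since $\cP$ is flat over the first factor, a local free resolution of $\DD A$ shows that $p_1^*A\otimes\cP\cong\mathcal{H}om(p_1^*\DD A,\cP)$. So the left-hand side is $\Hom(p_1^*\DD A\otimes p_2^*B,\cP)$. By symmetry, so is the right-hand side.
\end{proof}

\section{Polyhedra and Harder--Narasimhan strata}
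In this section we describe all stability conditions at once by convex geometry. From now on Assumption~\ref{assum} is in force, except where we return to a general $\cB$.

\subsection{The polyhedron of a sheaf}
Let $E\in\cH_b(d)$ and $I\subset[r]$. If $\cC_b$ has a subcurve of type $I$, let $E^I$ be the largest subsheaf supported on it, and set $a_I(E)=d(E^I)$. In particular $a_\emptyset(E)=0$. If there is no such subcurve, set $a_I(E)=-\infty$. Define
\[
\Pi(E):=\{x\in\RR^r_d: x(I)\geq a_I(E)\text{ for all }I\}.
\]
For $\emptyset\neq I\neq[r]$, let $S_{I,n}\subset\cH(d)$ be the locus $a_I=n$. A point $E\in S_{I,n}$ gives a splitting $\nu_I(E)=(E^I,E/E^I)$ with underlying sheaf $\gr_IE\in S_{I,n}$. We call $Y\subset S_{I,n}$ \emph{saturated} if a point $E\in S_{I,n}$ lies in $Y$ exactly when $\gr_IE$ does.

\begin{lemma}\label{lem:poly}
\emph{(1)} The function $a_I$ is upper semicontinuous.

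\emph{(2)} We have $a_I+a_J\leq a_{I\cap J}+a_{I\cup J}$.

\emph{(3)} For $E\in S_{I,n}$ we have $\Pi(\gr_IE)=\Pi(E)\cap\{x(I)=n\}$. If $J\subset I$ or $J\supset I$, then $a_J(\gr_IE)=a_J(E)$.

\emph{(4)} The polyhedron $\Pi(E)$ is non-empty.
\end{lemma}
\begin{proof}
(1) Let $n\in|I|\rho+\ZZ$. Then $a_I(E)\geq n$ if and only if $E$ has a subsheaf $E'$ of type $I$ with $d(E')=n$. The type is read off from the numbers $\chi(E'(s_i))-\chi(E')$. So such subsheaves form an open and closed part of a relative Quot scheme, which is proper over $\cH(d)$.

(2) We have $E^I\cap E^J=E^{I\cap J}$, and $E^I+E^J$ has finite colength in $E^{I\cup J}$.

(3) If $J$ is the type of a subcurve, then
\[
a_J(\gr_IE)=a_{J\cap I}(E)+a_{J\cup I}(E)-n\geq a_J(E).
\]
This gives the second assertion, and $\Pi(\gr_IE)\subset\Pi(E)$. Taking $J=I$ and $J=I^c$ shows that $x(I)=n$ on $\Pi(\gr_IE)$. The reverse inclusion follows from $x(J)=x(J\cap I)+x(J\cup I)-x(I)$.

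(4) By (3) we may assume that $E$ is a direct sum of sheaves on the irreducible components. In that case the claim is clear.
\end{proof}

\subsection{Semistable loci}
For $\Delta\subset\RR^r_d$ put
\[
\cH^\Delta:=\{E\in\cH(d):\Pi(E)\cap\Delta\neq\emptyset\}.
\]
For a point $\alpha$, the set $\cH^\alpha$ is the open substack of $\alpha$-semistable sheaves. We write $\Phi^\alpha$ for $\Phi^{\cH^\alpha}$.

The hyperplanes $x(I)\in\frac12\ZZ$, for $\emptyset\neq I\neq[r]$, form a locally finite rational arrangement. Hence $\cH^{\alpha'}\subset\cH^\alpha$ for all $\alpha'$ near $\alpha$, and equality holds for some rational $\alpha'$. We call $\alpha$ \emph{generic} if it lies on none of these hyperplanes. A generic $\alpha$ defines a general polarization on each $\cC_b$.

Let $\cE_i$ be the line bundle on $\cH$ whose fiber at $E$ is the fiber of $E$ at $s_i$. For $u\in\ZZ^r$, the line bundle $\cE^u=\bigotimes\cE_i^{u_i}$ has weight $u(I_\nu)$ at $\nu$.

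\begin{lemma}\label{lem:ss}
Let $\alpha\in\RR^r_d$ be rational.
\begin{enumerate}
\item The stack $\cH^\alpha$ is quasi-compact, and it has a good moduli space $H^\alpha$ which is projective over $\cB$.
\item There are $h>0$ and a line bundle $\cL_\alpha$ on $\cH(d)$ of central weight zero, with weight $h(\alpha(I_\nu)-n_\nu)$ at each $\nu$, whose restriction to $\cH^\alpha$ descends to a very ample line bundle on $H^\alpha$.
\item Let $A\in\QCoh(\cH^\alpha)$. Suppose that for each $u\in\ZZ^r$ we have $\Gamma(A\otimes\cE^u\otimes\cL_\alpha^t)=0$, either for all $t\gg0$ or for all $t\ll0$. Then $A=0$.
\end{enumerate}
\end{lemma}
The proof is given in Subsection~\ref{subsec:ss}. By (1), the stack $\cH^\Delta$ is quasi-compact and open whenever $\Delta$ is compact.

\begin{lemma}\label{lem:cut}
Consider a property of quasi-compact open substacks of $\cH(d)$. Suppose that it holds for every $\cH^\alpha$, and that it holds for $U_1\cup U_2$ whenever it holds for $U_1$, $U_2$ and $U_1\cap U_2$. Then it holds for $\cH^\Delta$ for every non-empty compact convex set $\Delta$.
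\end{lemma}
\begin{proof}
Cut $\Delta$ by a hyperplane into closed pieces $\Delta_1$ and $\Delta_2$, with intersection $\Delta_0$. Since $\Pi(E)$ is convex, we have
\[
\cH^\Delta=\cH^{\Delta_1}\cup\cH^{\Delta_2},\qquad \cH^{\Delta_1}\cap\cH^{\Delta_2}=\cH^{\Delta_0}.
\]
So if the property fails for $\Delta$, it fails for some $\Delta_i$. Bisecting each coordinate in turn, we obtain nested compact convex sets for which it fails and which shrink to a point $\alpha$. The corresponding open substacks are eventually equal to $\cH^\alpha$. This is a contradiction.
\end{proof}

\subsection{Harder--Narasimhan strata}
Fix $\alpha\in\RR^r_d$, and use the standard inner product on $\RR^r$. Let $S^\alpha_x$ be the set of $E$ such that $x$ is the point of $\Pi(E)$ nearest to $\alpha$. Let $U^\alpha_t=\cH^\Delta$, where $\Delta$ is the closed ball of radius $t$ around $\alpha$. Then $U^\alpha_0=S^\alpha_\alpha=\cH^\alpha$, and the $U^\alpha_t$ exhaust $U^\alpha_\infty:=\cH(d)$.

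Let $0\neq\xi\in\RR^r_0$. Let $\cF(\xi)$ be the chain of proper non-empty subsets of the form $\{i:\xi_i\geq s\}$. For $I\in\cF(\xi)$ put $c_I=\min_{i\in I}\xi_i-\max_{j\notin I}\xi_j>0$. Then
\begin{align}\label{eq:abel}
\langle\xi,z\rangle=\sum_{I\in\cF(\xi)}c_I\,z(I)\quad\text{for }z\in\RR^r_0,\qquad \xi(I)\geq c_I/2.
\end{align}
The equality is summation by parts. The inequality holds because the means of $\xi$ on $I$ and on $I^c$ differ by at least $c_I$. Note also that $\max_Ic_I\to\infty$ as $|\xi|\to\infty$.

The next lemma is a form of the usual description of the nearest point of a base polyhedron; compare~\cite{Fu}.

\begin{lemma}\label{lem:HN}
\emph{(1)} Each ball contains only finitely many $x$ with $S^\alpha_x\neq\emptyset$.

\emph{(2)} Let $t=|x-\alpha|>0$. Then $S^\alpha_x\subset\cH^x$, and $S^\alpha_x$ is open and closed in $U^\alpha_t\setminus U^\alpha_{t-\varepsilon}$ for small $\varepsilon>0$.

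\emph{(3)} For each $I\in\cF(x-\alpha)$, the stratum $S^\alpha_x$ is a saturated subset of $S_{I,x(I)}$.
\end{lemma}
\begin{proof}
Let $x\in\Pi(E)$ and $\xi=x-\alpha\neq0$. Call $J$ \emph{tight} if $x(J)=a_J(E)$. We claim that $x$ is the nearest point if and only if every $I\in\cF(\xi)$ is tight.

If they are all tight, then \eqref{eq:abel} gives $\langle\xi,x'-x\rangle\geq0$ for $x'\in\Pi(E)$, so $x$ is nearest. Conversely, let $x$ be nearest, and take $I\in\cF(\xi)$, $i\in I$ and $j\notin I$. Decreasing $x_i$ and increasing $x_j$ by the same small amount brings $x$ closer to $\alpha$. So some tight set $J_{ij}$ contains $i$ but not $j$. By Lemma~\ref{lem:poly}(2), unions and intersections of tight sets are tight. Hence $I=\bigcup_i\bigcap_jJ_{ij}$ is tight.

Now (3) follows from the claim and Lemma~\ref{lem:poly}(3), since $\cF(\xi)$ is a chain. The claim also shows that $x$ is the orthogonal projection of $\alpha$ to an intersection of hyperplanes of the arrangement. This gives (1). Hence $U^\alpha_t\setminus U^\alpha_{t-\varepsilon}$ is the disjoint union of the strata at distance $t$. The stratum $S^\alpha_x$ is its intersection with $\cH^x$, which gives (2).
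\end{proof}

\subsection{Vanishing of local cohomology}
The following criterion is proved in Subsection~\ref{subsec:vanish}.

\begin{prop}\label{prop:vanish}
Let $Y\subset S_{I,n}$ be saturated and locally closed, and let $A\in\APerf(V)$ for an open substack $V\supset Y$. Suppose that all weights of $A$ at $\nu_I(E)$ are less than $N_I$, for every $E\in Y$. Then $\Gamma_Y(A)=0$.
\end{prop}

Together with Lemma~\ref{lem:HN}, it gives the following. The case $t'=\infty$ is obtained by passing to the limit.

\begin{cor}\label{cor:quant}
Let $0\leq t\leq t'\leq\infty$ and $A\in\APerf(U^\alpha_{t'})$. Suppose that for each stratum $S^\alpha_x$ with $t<|x-\alpha|\leq t'$ there is $I\in\cF(x-\alpha)$ such that $A$ has weights less than $N_I$ at $\nu_I(E)$ for all $E\in S^\alpha_x$. Then $\Gamma(U^\alpha_{t'},A)\cong\Gamma(U^\alpha_t,A)$.
\end{cor}

By \eqref{eq:abel}, the splittings which occur here satisfy $n_\nu>\alpha(I_\nu)$. If $|x-\alpha|$ is large, then $I$ can be chosen so that $n_\nu$ is large.

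\section{Fourier--Mukai transform of positive complexes}\label{sec:transform}
In this section we show that $\Phi$ sends positive complexes to negative ones.

\subsection{Weights of the Arinkin sheaf}
We say that a complex \emph{lies in the window $x\in\RR^r$} if its weights at each splitting $\nu$ lie in $x(I_\nu)+[-N_\nu/2,N_\nu/2]$. A splitting $\nu$ of $F$ gives a weight decomposition $\cP_F=\bigoplus_m\cP_{\nu,m}$.

\begin{prop}\label{prop:P}
\emph{(1)} Let $\nu$ have type $I$, and let $E\in\Supp\cP_{\nu,m}$. Then every $x\in\Pi(E)$ satisfies
\[
m-N_I/2\leq a_I(E)\leq x(I)\leq m+N_I/2.
\]

\emph{(2)} The sheaf $\cP_E$ lies in the window $x$ for every $x\in\Pi(E)$.

\emph{(3)} If $Y\subset\cH^x$ is locally closed, then $\Phi^Y(A)$ lies in the window $x$.
\end{prop}
\begin{proof}
The sheaf $\cP_{\nu,m}$ is a summand of a maximal Cohen--Macaulay sheaf on $\cH_b$. So its support is a union of irreducible components of $\cH_b$, and line bundles are dense in it.

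Let $E'\in\cH_b(d)$ be a line bundle in this support. By \eqref{eq:P} we have $m=\deg(E'|_{X_\nu})$. The subsheaf $E'^I$ has colength $N_I$ in $E'|_{X_\nu}$. So \eqref{eq:OX} gives
\[
a_I(E')=m-N_I/2,\qquad a_{I^c}(E')=d-m-N_I/2.
\]
By semicontinuity, these are lower bounds for $a_I(E)$ and $a_{I^c}(E)$. Since $x(I)\leq d-a_{I^c}(E)$, we obtain (1).

The sheaf $\cP$ is flat over both factors, so its derived fiber at $(E,F)$ can be computed in either order. Hence $m\in\wt_\nu(\cP_E)$ only if $E\in\Supp\cP_{\nu,m}$; here we use Lemma~\ref{lem:wt}(1). This proves (2).

By \eqref{eq:fiber}, the weight $m$ part of $\nu^*\Phi^Y(A)$ is $\Gamma_Y(A\otimes\cP_{\nu,m})$. It vanishes unless $Y$ meets $\Supp\cP_{\nu,m}$. So (3) follows from (1).
\end{proof}

\subsection{Convergence}
\begin{lemma}\label{lem:coh}
Let $Y$ be $\cH^\Delta$ for a compact convex set $\Delta$, or a stratum $S^\alpha_x$. Then $\Phi^Y$ preserves coherent complexes and perfect complexes.
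\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:HN}(2) and~\ref{lem:cut} and Mayer--Vietoris, we may assume that $Y=\cH^\alpha$. If $A$ is coherent, then so is $p_1^*A\otimes\cP$, by flatness over the first factor. If $A$ is perfect, this complex also has finite Tor-dimension over the second factor. Both properties are preserved by $p_{2*}$, by Lemma~\ref{lem:ss}(1).
\end{proof}

\begin{prop}\label{prop:conv}
Let $A\in\Coh^+(\cH(d))_{-e}$ and $\alpha\in\RR^r_d$. For $x\neq\alpha$ put $K_x=\Phi^{S^\alpha_x}(A)$.
\begin{enumerate}
\item If $F\in\Supp K_x$, $y\in\Pi(F)$ and $I\in\cF(x-\alpha)$, then $y(I)\geq-\mu_A(x(I))$.
\item On each quasi-compact open $V\subset\cH(e)$, the map $\Phi(A)\to\Phi^{U^\alpha_t}(A)$ is an isomorphism for $t\gg0$.
\end{enumerate}
In particular $\Phi(A)$ is coherent, and it is perfect if $A$ is perfect.
\end{prop}
\begin{proof}
Let $E\in S^\alpha_x$. By Proposition~\ref{prop:P}(2), the weights of $A\otimes\cP_F$ at $\nu_I(E)$ are at most $\mu_A(x(I))+y(I)+N_I/2$. If the inequality in (1) fails, this is less than $N_I$. Then $K_x|_F=0$ by Proposition~\ref{prop:vanish} and \eqref{eq:fiber}. This proves (1).

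For $F\in V$ we can choose $y\in\Pi(F)$ in a fixed bounded set. If $|x-\alpha|$ is large, then $x(I)$ is large for some $I\in\cF(x-\alpha)$, so $-\mu_A(x(I))$ is large. By (1) we get $K_x|_V=0$, and (2) follows.
\end{proof}

\subsection{Weights of the transform}
\begin{prop}\label{prop:rot}
Let $A\in\Coh^+(\cH(d))_{-e}$ and $m\in\wt_\nu(\Phi A)$. Then there are a splitting $\nu'$ in $\cH(d)$ with $X_{\nu'}=X_\nu$ and a weight $m'\in\wt_{\nu'}(A)$ such that
\begin{align}\label{eq:rot}
m-N_\nu/2\leq n_{\nu'},\qquad -n_\nu\leq m'-N_\nu/2.
\end{align}
\end{prop}
\begin{proof}
Let $I=I_\nu$, and let $F$ be the underlying sheaf of $\nu$. By Proposition~\ref{prop:conv}, the weight $m$ part of $\nu^*\Phi A$ is $\Gamma(U^\alpha_t,A\otimes\cP_{\nu,m})$ for all $t\gg0$. So $\Gamma(\cH(d),A\otimes\cP_{\nu,m})\neq0$.

By Proposition~\ref{prop:P}(1), the sheaf $\cP_{\nu,m}$ is supported on the finitely many sets $S_{I,n'}$ with $|n'-m|\leq N_I/2$. Hence $\Gamma_{S_{I,n'}}(A\otimes\cP_{\nu,m})\neq0$ for one such $n'$. By Proposition~\ref{prop:vanish}, the complex $A\otimes\cP_{\nu,m}$ has a weight at least $N_I$ at some splitting $\nu'$ of type $I$ and degree $n'$. This splitting lies over the same point of $\cB$ as $F$.

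Every $y\in\Pi(F)$ satisfies $y(I)=n_\nu$. So the weights of $\cP_F$ at $\nu'$ are at most $n_\nu+N_I/2$. Therefore $A$ has a weight $m'\geq N_I/2-n_\nu$ at $\nu'$.
\end{proof}

\begin{cor}\label{cor:adj}
The functor $\Phi$ sends $\Coh^+(\cH(d))_{-e}$ to $\Coh^-(\cH(e))_d$. It has the left adjoint $\DD\Phi\DD$.
\end{cor}
\begin{proof}
By \eqref{eq:rot}, we have
\[
\mu_{\Phi A}(n)\leq\ell r^2+\sup\{n':\mu_A(n')\geq-n\}.
\]
The supremum is less than $\infty$, because $\mu_A(n')\to-\infty$ as $n'\to+\infty$. It tends to $-\infty$ as $n\to-\infty$, because $\mu_A$ is bounded above on every half-line $[n_0,\infty)$. The adjunction is Lemma~\ref{lem:adj}.
\end{proof}

\section{Equivalence of categories}
In this section we prove Theorem~\ref{thm:main}. For $\alpha\in\RR^r_d$, let $\cW_\alpha\subset\QCoh(\cH(e))_d$ be the category $\IndL_{\mathcal N}$ for the window $\alpha$. Thus on each quasi-compact open set, its objects are generated under colimits by perfect complexes in the window $\alpha$. By Proposition~\ref{prop:P}(3) and Lemma~\ref{lem:coh}, the image of $\Phi^\alpha$ lies in $\cW_\alpha$.

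\subsection{Orthogonality of the unstable strata}
\begin{lemma}\label{lem:orth}
Let $x\in\RR^r_d$ and $\beta\in\RR^r_e$, and let $K\in\Perf(\cH(e))_d$ lie in the window $x$. Suppose that
\begin{align}\label{eq:half}
\langle x-\alpha,y-\beta\rangle>0\quad\text{for all }F\in\Supp K\text{ and }y\in\Pi(F).
\end{align}
Then $\Hom_{U^\beta_t}(K,B)=0$ for all $B\in\cW_\alpha$ and $0\leq t\leq\infty$.
\end{lemma}
\begin{proof}
It suffices to show that $\Gamma_{S^\beta_y}(\DD K\otimes B)=0$ for every $y$, including $y=\beta$. This functor of $B$ commutes with colimits. So we may assume that $B$ is a perfect complex in the window $\alpha$, defined on a quasi-compact open neighborhood of $S^\beta_y$.

We may also assume that $S^\beta_y$ meets $\Supp K$. Then $\langle x-\alpha,y-\beta\rangle>0$, and in particular $y\neq\beta$. By \eqref{eq:abel} there is $J\in\cF(y-\beta)$ with $x(J)>\alpha(J)$. At splittings of type $J$, the weights of $\DD K\otimes B$ are at most $\alpha(J)-x(J)+N_J<N_J$. Now apply Proposition~\ref{prop:vanish}.
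\end{proof}

\begin{prop}\label{prop:orth}
Let $A\in\Coh^+(\cH(d))_{-e}$ be perfect, and let $B\in\cW_\alpha$. Then the map $\Hom(\Phi^\alpha A,B)\to\Hom(\Phi A,B)$ is an isomorphism.
\end{prop}
\begin{proof}
Let $K_x$ be as in Proposition~\ref{prop:conv}, and put $\xi=x-\alpha$. The complex $K_x$ is perfect. It lies in the window $x$ by Proposition~\ref{prop:P}(3). For $F\in\Supp K_x$, $y\in\Pi(F)$ and any $\beta\in\RR^r_e$, Proposition~\ref{prop:conv}(1) and \eqref{eq:abel} give
\begin{align}\label{eq:est}
\langle\xi,y-\beta\rangle\geq\sum_{I\in\cF(\xi)}c_I\bigl(-\mu_A(x(I))-\beta(I)\bigr).
\end{align}

First fix $x$. If we move $\beta$ far enough in the direction $-\xi$, the right-hand side becomes positive. So Lemma~\ref{lem:orth} gives $\Hom(K_x,B)=0$. It follows that
\begin{align}\label{eq:finite}
\Hom(\Phi^\alpha A,B)\cong\Hom(\Phi^{U^\alpha_t}A,B)\quad\text{for all }t<\infty.
\end{align}

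Since $\Phi A$ is a limit in the first argument of $\Hom$, the remaining strata must be treated together. So now fix $\beta$. As $x(I)\geq\alpha(I)$, every bracket in \eqref{eq:est} is at least $-M$ for a constant $M>0$ independent of $x$. Choose $I$ with $c_I$ maximal. Then $x(I)\geq\alpha(I)+c_I/2$ tends to infinity with $|\xi|$. So the bracket for this $I$ exceeds $rM$ once $|\xi|>t_0$, for some $t_0$. Thus \eqref{eq:half} holds for all $K_x$ with $|\xi|>t_0$, with the same $\beta$.

Let $K$ be the fiber of $\Phi A\to\Phi^{U^\alpha_{t_0}}A$. By Proposition~\ref{prop:conv}(2), its restriction to $U^\beta_t$ for $t<\infty$ is a finite iterated extension of objects $K_x$ with $|\xi|>t_0$. Lemma~\ref{lem:orth} gives $\Hom_{U^\beta_t}(K,B)=0$. Taking the limit over $t$, we get $\Hom(K,B)=0$. Together with \eqref{eq:finite}, this proves the proposition.
\end{proof}

\subsection{Full faithfulness on a semistable locus}
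\begin{prop}\label{prop:ff}
For every $\alpha\in\RR^r_d$, the functor $\Phi^\alpha\colon\Perf(\cH^\alpha)_{-e}\to\Perf(\cH(e))_d$ is fully faithful.
\end{prop}
\begin{proof}
We may assume that $\alpha$ is rational. Consider the line bundles $\Lambda=\cL_\alpha^t\otimes\cE^u$ with $t\geq1$ and $u([r])=-e$. They are positive, with weights
\[
h(\alpha(I_\nu)-n_\nu)+u(I_\nu)
\]
for some $h>0$. By Lemma~\ref{lem:ss}(3), their restrictions split generate $\Perf(\cH^\alpha)_{-e}$. So we fix such a $\Lambda$ and an object $A\in\Perf(\cH^\alpha)_{-e}$, and we consider maps from $\Lambda$ to $A$.

Choose a generic $\beta\in\RR^r_e$ with $|\beta(I)+u(I)|<1/2$ for all $I$. Put $G=\Phi^\alpha(-)|_{\cH^\beta}$.

\smallskip
\emph{Reduction to $G$.}
Let $F\in\cH^\beta$. At a splitting with $n_\nu>\alpha(I_\nu)$, the weights of $\Lambda\otimes\cP_F$ are less than $1/2+N_\nu/2\leq N_\nu$. By Corollary~\ref{cor:quant} and \eqref{eq:fiber}, the map $\Phi\Lambda\to\Phi^\alpha\Lambda$ is an isomorphism on $\cH^\beta$.

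Next let $m\in\wt_\nu(\Phi\Lambda)$ and $I=I_\nu$. The second inequality in \eqref{eq:rot} gives $-n_\nu\leq h(\alpha(I)-n_{\nu'})-\beta(I)$. Combining this with the first inequality, and using \eqref{eq:op} for the lower bound, we obtain
\[
\left|m-\alpha(I)-\frac{n_\nu-\beta(I)}{h}\right|\leq\frac{N_I}{2}.
\]
The complex $\Phi^\alpha A$ lies in the window $\alpha$. Hence $\DD\Phi\Lambda\otimes\Phi^\alpha A$ has weights less than $N_I$ when $n_\nu>\beta(I)$. Proposition~\ref{prop:orth} and Corollary~\ref{cor:quant} now give isomorphisms
\[
\Hom(\Phi^\alpha\Lambda,\Phi^\alpha A)\cong\Hom(\Phi\Lambda,\Phi^\alpha A)\cong\Hom_{\cH^\beta}(G\Lambda,GA),
\]
whose composition is the restriction map. It remains to show that $G$ induces an isomorphism on $\Hom_{\cH^\alpha}(\Lambda,A)$.

\smallskip
\emph{Reduction to fine compactified Jacobians.}
Let $\mathcal T\subset\Perf(\cH^\alpha)_{-e}$ be the subcategory of objects in the window $-\beta$. Since $\beta$ is generic, their weights lie in the interior of each interval. Every splitting in $\cH^\alpha$ has $n_\nu=\alpha(I_\nu)$, so $\Lambda|_{\cH^\alpha}\in\mathcal T$.

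Choose a generic $\alpha'$ so close to $\alpha$ that $\cH^\alpha=U^{\alpha'}_{|\alpha-\alpha'|}$. Let $A_1,A_2\in\mathcal T$ and $F\in\cH^\beta$. Both $\DD A_1\otimes A_2$ and $A_i\otimes\cP_F$ have weights less than $N_\nu$ at all splittings in $\cH^\alpha$. By Corollary~\ref{cor:quant},
\[
\Hom_{\cH^\alpha}(A_1,A_2)\cong\Hom_{\cH^{\alpha'}}(A_1,A_2),\qquad GA_i\cong(\Phi^{\alpha'}A_i)|_{\cH^\beta}.
\]
The map $\Hom_{\cH^{\alpha'}}(A_1,A_2)\to\Hom_{\cH^\beta}(\Phi^{\alpha'}A_1,\Phi^{\alpha'}A_2)$ is a map of coherent complexes on $\cB$. Its derived fiber at each $b$ is an isomorphism by Theorem~\ref{thm:MRV}. So it is an isomorphism, and $G|_{\mathcal T}$ is fully faithful.

By Lemma~\ref{lem:adj}, the functor $G$ has the left adjoint $G^L=\DD(\Phi^\beta\DD(-)|_{\cH^\alpha})$. By Proposition~\ref{prop:P}(3), this adjoint takes values in $\mathcal T$. So it is also left adjoint to the fully faithful functor $G|_{\mathcal T}$, and the counit $G^LG\Lambda\to\Lambda$ is an isomorphism on $\cH^\alpha$. Therefore $\Hom(G\Lambda,GA)\cong\Hom_{\cH^\alpha}(\Lambda,A)$, as required.
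\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}
Cover $\cB$ by finitely many \'etale charts which satisfy Assumption~\ref{assum}. By Corollary~\ref{cor:adj} on the charts and Lemma~\ref{lem:adj}, we have an adjoint pair $(\DD\Phi\DD,\Phi)$ over $\cB$. Both functors preserve perfect complexes. We must show that the unit and counit are isomorphisms, and this can be checked on the charts.

Let $A,A'\in\Coh^+(\cH(d))_{-e}$ be perfect. For a quasi-compact open immersion $j\colon U\hookrightarrow\cH(d)$, we have $\Phi(j_*j^*A')=\Phi^UA'$. So $\Phi$ induces a map
\begin{align}\label{eq:U}
\Hom_U(A,A')=\Hom(A,j_*j^*A')\to\Hom(\Phi A,\Phi^UA').
\end{align}
For $U=\cH^\alpha$ this map factors through $\Hom(\Phi^\alpha A,\Phi^\alpha A')$. It is then an isomorphism by Propositions~\ref{prop:ff} and~\ref{prop:orth}. Both sides of \eqref{eq:U} satisfy Mayer--Vietoris in $U$. By Lemma~\ref{lem:cut}, the map is an isomorphism for every $U=U^\alpha_t$ with $t<\infty$. Taking the limit over $t$ gives
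\[
\Hom(A,A')\cong\Hom(\Phi A,\Phi A').
\]

Thus $\Phi$ is fully faithful on positive perfect complexes, for all $d$ and $e$. Hence $\DD\Phi\DD$ is fully faithful on negative perfect complexes. So the unit and the counit are isomorphisms on perfect complexes. Applying Lemma~\ref{lem:wt}(3) to their cones finishes the proof.
\end{proof}

\section{Limit categories at all levels}
In this section we prove Theorem~\ref{thm:level} and Corollary~\ref{cor:main}.

\subsection{Proof of Theorem~\ref{thm:level}(1)}
\begin{proof}
The numbers $\eta_\nu$ and $N_\nu$ are bounded. So a complex satisfying \eqref{window} is positive if $\kappa>0$, and negative if $\kappa<0$.

Let $\kappa>0$, let $A$ satisfy \eqref{window} for $(\kappa,\eta)$, and let $m\in\wt_\nu(\Phi A)$. With the notation of Proposition~\ref{prop:rot}, we have $-n_\nu\leq m'-N_\nu/2\leq\eta_\nu-\kappa n_{\nu'}$. Hence
\begin{align}\label{eq:chain}
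m-\frac{N_\nu}{2}\leq n_{\nu'}\leq\frac{\eta_\nu+n_\nu}{\kappa}.
\end{align}
By \eqref{eq:op}, the complex $\Phi A$ satisfies \eqref{window} for $(-1/\kappa,\eta/\kappa)$. If it attains the upper endpoint at $\nu$, then all of these inequalities are equalities. In that case $A$ attains its upper endpoint at $\nu'$, and $\kappa n_{\nu'}=\eta_\nu+n_\nu$.

Let $(-)$ be the condition that the upper endpoint is not attained for $n_\nu\ll0$. Let $(+)$ be the same condition for $n_\nu\gg0$. We have shown that $\Phi$ preserves both conditions. By Lemma~\ref{lem:wt}(2) and \eqref{eq:op}, the functor $\DD$ replaces $(\kappa,\eta)$ by $(-\kappa,-\eta)$ and exchanges $(-)$ with $(+)$.

So $\Phi$ sends $\LL(\cH(d))_{\kappa,\eta}$ into $\LL(\cH(e))_{-1/\kappa,\eta/\kappa}$, and $\DD\Phi\DD$ sends the second category into the first. These functors are mutually inverse by Theorem~\ref{thm:main}.
\end{proof}

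\subsection{Proof of Theorem~\ref{thm:level}(2)}
\begin{proof}
We first work under Assumption~\ref{assum}. Let $\alpha\in\RR^r_d$ be the vector of $\eta$, so that $\cH^{\eta\text{-ss}}=\cH^\alpha$. Write $\LL_\alpha=\LL(\cH(e))_{0,\eta}$. By \eqref{eq:op}, an object of $\LL_\alpha$ avoids the lower endpoint for $n_\nu\gg0$.

\smallskip
\emph{The image of $\Coh(\cH^\alpha)_{-e}$ lies in $\LL_\alpha$.}
Let $A\in\Coh(\cH^\alpha)_{-e}$. We know that $\Phi^\alpha A$ lies in the window $\alpha$. Let $\nu$ have type $I$, and let $m=\alpha(I)+N_I/2$. By Proposition~\ref{prop:P}(1), the support of $\cP_{\nu,m}$ in $\cH^\alpha$ is contained in $Y=S_{I,\alpha(I)}\cap\cH^\alpha$. This set is closed in $\cH^\alpha$, and it is saturated by Lemma~\ref{lem:poly}(3).

The splittings in $\cH^\alpha$ form a bounded family. By Lemma~\ref{lem:wt}(1), the weights of $A$ are those of a perfect complex, so they are bounded by a constant $M$. The weights of $A\otimes\cP_{\nu,m}$ at $\nu_I(E)$ for $E\in Y$ are then at most $M+n_\nu+N_I/2$. For $n_\nu\ll0$, Proposition~\ref{prop:vanish} gives $m\notin\wt_\nu(\Phi^\alpha A)$.

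\smallskip
\emph{Perfect objects of $\LL_\alpha$ are compact in $\cW_\alpha$.}
Let $K$ be such an object, and fix $\beta\in\RR^r_e$. If $B$ lies in the window $\alpha$, then $\DD K\otimes B$ has weights less than $N_\nu$ for $n_\nu\gg0$, uniformly in $B$. So there is $t$ such that $\Gamma_{S^\beta_y}(\DD K\otimes B)=0$ for all $|y-\beta|>t$ and all $B\in\cW_\alpha$. Hence $\Hom(K,-)=\Hom_{U^\beta_t}(K,-)$ on $\cW_\alpha$, and this functor commutes with colimits.

Together with Proposition~\ref{prop:ff}, this shows that $\Phi^\alpha\colon\QCoh(\cH^\alpha)_{-e}\to\cW_\alpha$ is fully faithful. Its image is generated by compact objects.

\smallskip
\emph{Essential surjectivity.}
It suffices to show that an object $B\in\cW_\alpha$ which is right orthogonal to the image is zero. By Proposition~\ref{prop:orth} and Theorem~\ref{thm:main}, such a $B$ is right orthogonal to every negative perfect complex. In particular
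\[
\Gamma(\cH(e),B\otimes\cE^u\otimes\cL_\beta^t)=0
\]
for all rational $\beta\in\RR^r_e$, all $u\in\ZZ^r$ and all $t\geq1$.

Fix $\beta$ and $u$. For $t\gg0$, the tensor product of $\cE^u\otimes\cL_\beta^t$ with any complex in the window $\alpha$ has negative weights whenever $n_\nu>\beta(I_\nu)$. By Proposition~\ref{prop:vanish}, the $\beta$-unstable strata contribute nothing, and the cohomology above also vanishes on $\cH^\beta$. Lemma~\ref{lem:ss}(3) gives $B|_{\cH^\beta}=0$. These open sets cover $\cH(e)$, so $B=0$.

Thus $\QCoh(\cH^\alpha)_{-e}\simeq\cW_\alpha$. Passing to compact objects, we obtain $\Perf(\cH^\alpha)_{-e}\simeq\LL_\alpha\cap\Perf$.

\smallskip
\emph{Coherent complexes.}
Let $B\in\LL_\alpha$ and $E\in\cH^\alpha$. Then $\DD B\otimes\cP_E$ has weights less than $N_\nu$ for $n_\nu\gg0$, uniformly in $E$. So on $\cH^\alpha$ we have $\Phi\DD B=\Phi^{U^\beta_t}\DD B$ for $t\gg0$. By Lemmas~\ref{lem:coh} and~\ref{lem:adj}, the functor $B\mapsto\DD(\Phi\DD B|_{\cH^\alpha})$ is left adjoint to $\Phi^\alpha\colon\Coh(\cH^\alpha)_{-e}\to\LL_\alpha$, and it preserves perfect complexes. The unit and counit are isomorphisms on perfect complexes. By Lemma~\ref{lem:wt}(3), they are isomorphisms.

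\smallskip
\emph{General $\cB$.}
The last adjunction is defined over any $\cB$, so the statement for $\Coh$ follows. For $\QCoh$, choose an \'etale cover which satisfies Assumption~\ref{assum}. All its iterated fiber products satisfy it too. By descent the functor is fully faithful, and the local preimages of an object of $\IndL_{\mathcal N}$ glue. Conversely the image lies in $\IndL_{\mathcal N}$, because $\QCoh(\cH^{\eta\text{-ss}})$ is generated by perfect complexes.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:main}}
\begin{proof}
(1) Tensoring with $\Theta^{\pm1}$ changes the level by $\pm1$, and changes $\eta$ by a class pulled back from $C$. Theorem~\ref{thm:level}(1), read in either direction, replaces a non-zero level $\kappa$ by $-1/\kappa$. By the Euclidean algorithm, these operations take any rational level to zero. Now apply Theorem~\ref{thm:level}(2).

(2) A complex $A$ lies in $\Theta^{\pm1}\otimes\Coh^{\mathrm{bd}}$ exactly when $\mu_A(n)\pm n$ is bounded above, by \eqref{eq:op}. So \eqref{eq:rot} shows that $\Phi$ sends $\Theta\otimes\Coh^{\mathrm{bd}}$ into $\Theta^{-1}\otimes\Coh^{\mathrm{bd}}$. Then $\DD\Phi\DD$ sends the second category into the first, and Theorem~\ref{thm:main} applies.
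\end{proof}

\section{Proofs of some lemmas}

\subsection{Proof of Lemma~\ref{lem:local}}\label{subsec:local}
\begin{proof}
Fix $b\in\cB$. The map $\cC_b\to C$ is \'etale over some point of $C$, which gives (a) on an \'etale neighborhood of $b$.

For (b), choose a vector with the required property for the curve $\cC_b$. Subcurves of the fibers correspond to factorizations of the characteristic polynomial, so they are parametrized by a scheme finite over $\cB$. On this scheme the type and the degree of $\eta$ are locally constant. Remove from $\cB$ the images of the connected components which do not meet the fiber over $b$.

The stack of reduced proper lci curves with $r$ marked smooth points is algebraic and smooth~\cite[Moduli of Curves]{SP}. Choose a smooth affine chart $\cB''$ at $(\cC_b,s_i(b))$. Shrink it so that the curves are connected with planar singularities and $\sum s_i$ is ample. \'Etale locally, the classifying map lifts to $\cB\to\cB''$. Its graph in $\cB'=\cB\times\cB''$ gives (c). The same graph construction shows that (c) is preserved by affine \'etale base change.

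To see that $\cH'$ is smooth, it suffices to show that deformations of a pair $(X,E)$ are unobstructed; compare~\cite{FGS,MRV1}. Since $X$ is a curve, this is a question at the singular points. There a deformation of the pair over an Artin ring $R$ is given by a square matrix over $R[[z_1,z_2]]$. The sheaf is its cokernel, and the curve is defined by its determinant. Such a matrix lifts along any surjection of Artin rings.

Line bundles are dense in the fibers by~\cite[Remark~2.5]{T1}, whose argument applies to any reduced planar curve. So the fibers have constant pure dimension, and $\cH'\to\cB'$ is flat because both stacks are smooth.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:ss}}\label{subsec:ss}
\begin{proof}
Choose an integer $a$ such that $q_i:=\alpha_i-\rho+a>0$ for all $i$. Let $D$ be a sufficiently divisible multiple of $\sum q_is_i$, and write $E'=E(a\sum s_i)$. By \eqref{def:deg}, the sheaf $E$ is $\alpha$-semistable if and only if $E'$ is semistable for the polarization $D$. Being of rank one on each component is the open and closed condition $\chi(E'(s_i))-\chi(E')=1$ for all $i$. So (1) follows from Simpson's construction~\cite[Theorem~1.21]{Si}.

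Let $P$ be the Hilbert polynomial of $E'$. The same construction shows that for $v'\gg v\gg0$ a power of the line bundle
\[
\det\Gamma(E'(v'D))^{P(v)}\otimes\det\Gamma(E'(vD))^{-P(v')}
\]
descends to a very ample line bundle on $H^\alpha$. This line bundle is defined on all of $\cH(d)$. Its central weight is zero, and its weight at $\nu$ is $(P(v')-P(v))(\alpha(I_\nu)-n_\nu)$. This proves (2).

Let $f\colon\cH^\alpha\to H^\alpha$ be the good moduli space map. Any $\dim H^\alpha+1$ consecutive powers of a very ample line bundle generate $\QCoh(H^\alpha)$; see~\cite{Or}. So the hypothesis of (3) gives $f_*(A\otimes\cE^u)=0$ for all $u$.

Consider the $\mathbb G_m^r$-torsor $T=\Spec\bigoplus_u\cE^u$ over $\cH^\alpha$. An automorphism of $E$ is a scalar on each component of the curve, so $T$ has trivial stabilizers. It is cohomologically affine over $H^\alpha$, and hence affine over $H^\alpha$ by Serre's criterion; see~\cite[Section~3]{Al}. The direct image of $A|_T$ on $H^\alpha$ is zero. So $A|_T=0$, and $A=0$.
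\end{proof}

\subsection{Proof of Proposition~\ref{prop:vanish}}\label{subsec:vanish}
\begin{proof}
We first describe the stratum in the smooth stack $\cH'$. Let $\cS$ be the stack of exact sequences $0\to F_1\to E\to F_2\to0$ with $E\in\cH'$, where $F_2$ is torsion-free, $F_1$ has type $I$, and $\chi(F_1)=n-|I|\rho$. Let $\cZ$ be the stack of such pairs $(F_1,F_2)$. These are open and closed in the stacks of filtered and graded points of $\cH'$. So they are smooth. At a graded point, their tangent complexes are the parts of weight $\geq0$ and of weight $0$ of the tangent complex of $\cH'$~\cite[Section~1]{HL2}.

Consider the open set of $\cH'$ where $E$ has no subsheaf of type $I$ with larger Euler characteristic. Over it, $\cS$ is the relative Quot scheme in the proof of Lemma~\ref{lem:poly}(1). Each non-empty fiber is a single reduced point, because $\Hom^0(F_1,F_2)=0$. So $\cS$ is closed in this open set, and $\cS\cap\cH(d)=S_{I,n}$ as sets.

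At a graded point, $\mathbb G_m$ acts trivially on the tangent space of $\cB'$. So the non-zero weight spaces in the tangent space of $\cH'$ are $\Ext^1(F_2,F_1)$, of weight $1$, and $\Ext^1(F_1,F_2)$, of weight $-1$. Both are sums of local terms. These terms may be computed over $k[[z_1,z_2]]$, since every extension is annihilated by the product of the equations of the two subcurves. Over this ring $\Ext^0$ and $\Ext^2$ vanish. So both spaces have dimension equal to the intersection number of the subcurves. This number is locally constant on $\cZ$, and it equals $N:=N_I$ on the components which meet $\cH$. We discard the other components.

It follows that $\pi\colon\cS\to\cZ$ is a vector bundle of rank $N$ and weight $1$. The normal bundle $\mathcal V$ of $\cS$ in $\cH'$ has rank $N$, and it has weight $-1$ along $\cZ$.

Since $Y$ is saturated, we have $Y=\pi^{-1}(Y_0)$ for the locally closed subset $Y_0=Y\cap\cZ$. By exhausting $\cZ$ and passing to the limit, we may assume that $Y_0$ is quasi-compact. By Lemma~\ref{lem:wt}(1), we may replace $A$ by its push-forward to an open substack of $\cH'$. Choose a quasi-compact open $\cZ^\circ\subset\cZ$ on which $A$ is defined and in which $Y_0$ is closed. Every point of $\cS$ specializes to its associated graded, so $A$ is defined on $\cS^\circ=\pi^{-1}(\cZ^\circ)$.

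Local cohomology along $\cS^\circ$ has an exhaustive increasing filtration with graded pieces $A_j[-N]$, where
\[
A_j=A|_{\cS^\circ}\otimes\det\mathcal V\otimes\operatorname{Sym}^j\mathcal V,\qquad j\geq0.
\]
So it suffices to show that $\Gamma_{Y_0}(\pi_*A_j)=0$. Scaling $F_1$ is central on $\cZ$, so only the weight zero part of $\pi_*A_j$ contributes.

On a small smooth chart $\Spec R$ of $\cZ^\circ$, the object $A_j$ is a bounded above complex of finitely generated graded modules over $R[t_1,\dots,t_N]$, where each $t_i$ has weight $-1$. Localize $R$ at a closed point over $Y_0$, and take a minimal graded free resolution. Its generators have the weights of the derived fiber of $A_j$. These are negative by hypothesis, so the resolution has no weight zero part.

The cohomology sheaves of the weight zero part of $\pi_*A_j$ are coherent. We have just shown that their supports do not meet $Y_0$. Hence $\Gamma_{Y_0}(\pi_*A_j)=0$.
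\end{proof}

\end{document}
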